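\documentclass[aps,onecolumn]{revtex4}

\usepackage{amsmath}
\usepackage{amssymb}

\def\lan{\langle}
\def\ran{\rangle}
\def\E{\mathbb{E}}
\def\tr{\mathrm{tr}\,}
\def\up{{\uparrow}}
\def\dn{{\downarrow}}

\begin{document}

\title{Critical decay of a lattice glass on the Bethe lattice: a proof of the Mode Coupling law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a hard-core lattice glass with finite connectivity obeys the critical law of Mode Coupling Theory.
On the Bethe lattice the plateau of its correlation function appears discontinuously.
At the transition, the grand-canonical correlation functions of all local observables approach their plateaus along a single curve,
which solves the Mode Coupling equation asymptotically and is regularly varying with exponent $-a$.
The exponent parameter is given by an exact static formula.
\end{abstract}

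\maketitle

A liquid close to its glass transition relaxes in two steps, separated by a plateau during which each particle is caged by its neighbors.
Mode Coupling Theory (MCT) \cite{mct} predicts that an infinitely long plateau appears abruptly at a critical density.
At that density all correlation functions should approach their plateaus along the same curve $\psi(t)$, which for $s\to0$ satisfies
\begin{equation}
\Big(s\int_0^\infty e^{-st}\psi(t)\,dt\Big)^2\simeq\lambda\,s\int_0^\infty e^{-st}\psi(t)^2\,dt .
\label{mcteq}
\end{equation}
The solution decays as $t^{-a}$, where
\begin{equation}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\lambda .
\label{gamma}
\end{equation}

These laws follow from closed equations of motion in fully connected systems such as the spherical $p$-spin model \cite{pspin}.
Replica arguments indicate that $\lambda$ is always a ratio $w_2/w_1$ of two static coefficients \cite{calta},
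and cavity expressions for this ratio were derived at the continuous transition of the Bethe lattice spin glass \cite{prr}.
At finite connectivity, however, the equations of motion do not close.
Montanari and Semerjian argued from scaling and simulations that MCT still governs the transition on Bethe lattices,
and proved inequalities between the relaxation time and a point-to-set length \cite{monsem}.
Polynomial bounds on relaxation times have been proved at some continuous transitions on trees \cite{dlp,cmrt}.
For kinetically constrained models, Perrupato and Rizzo derived Eq.\ (\ref{mcteq}) from properties of the dynamics observed numerically \cite{periz}.
For the hard-core model of Ref.\ \cite{ulm}, de Candia, Mauro and Coniglio found by Monte Carlo simulation
that the relaxation is consistent with MCT, with a fitted $\lambda\simeq0.785$ \cite{dmc}.
To our knowledge, Eq.\ (\ref{mcteq}) has not been proved at the discontinuous transition of any Hamiltonian model with finite connectivity.

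In this paper we prove it for the model of Refs.\ \cite{ulm,dmc}, with grand-canonical dynamics, and we obtain $\lambda$ from the statics.
No closure approximation is made, and no property of the transition is assumed.
The idea is to compare the slow response of a tree with the sum of the responses of its subtrees at depth $L$, and to compute the difference in two ways.
One gives the left side of Eq.\ (\ref{mcteq}) and the other the right side.
Both grow linearly with $L$, while the terms that we cannot compute stay bounded.

The model lives on the infinite tree with $z=k+1\ge5$ neighbors per site \cite{notagraph}; Ref.\ \cite{dmc} has $z=6$.
A particle points along one of the edges of its site, and the site at the other end must be empty.
We draw it as an arrow, so that each edge has a state $\tau\in\{0,\up,\dn\}$, and a site with an outgoing arrow touches no other arrow.
Each arrow has weight $\zeta$, the activity.
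We fix an edge $0$ and call one of its sides ``down''.
Each edge $v$ on that side has $k$ children.
We write $I_v$ for the set of edges strictly below $v$, and $\partial_n$ for the edges $n$ generations below $0$.
The partition functions of $I_v$ given $\tau_v=0,\up,\dn$ are proportional to $1,x,y$, where $x$ includes the weight of the arrow $\up$.
The messages $\eta_v=(x,y)$ obey
\begin{equation}
\eta_0=\frac{(\zeta,R)}{R+\zeta S},\qquad R=\prod_{i=1}^k(1+x_i),\qquad S=\sum_{i=1}^k y_i .
\label{bp}
\end{equation}
The law of $\tau_v$ is $\pi_v\propto(1,xy',x'y)$, where $(x',y')$ is the message from above.
The liquid measure $\mu$ corresponds to the homogeneous solution $\bar\eta$, with
$\bar y=1/(1+k\bar x)$ and $\zeta=\bar x(1+k\bar x)(1+\bar x)^k$. Its density is $\rho=z\bar x/[1+(z+1)\bar x]$.

In the dynamics, arrows are erased at rate $1$ and created at rate $\zeta$ wherever this is allowed.
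The Dirichlet form is the closure, from local functions, of the average of
$|\nabla g|^2=\sum_e(g-g\circ r_e)^2$, where $r_e$ erases edge $e$ \cite{books}.
Let $C_F(t)$ be the connected autocorrelation of a local observable $F$ in equilibrium.
The relaxation function $\phi(t)$ of Ref.\ \cite{dmc} is $C_F(t)/C_F(0)$ for the indicator of a given arrow.
We set $q=\phi(\infty)$ and $\psi(t)=\phi(t)-q$.

To describe the cages, draw a configuration from $\mu$, freeze the edges beyond distance $n$, and let $n\to\infty$.
The messages converge almost surely, by the martingale convergence theorem.
One says that reconstruction is possible if the limits are random \cite{mezmon}.
The limits define a Gibbs state $\lan\cdots\ran$, namely $\mu$ conditioned on its tail, and this state has trivial tail \cite{books}.
We call environment $\omega_v$ the upward messages at $v$ and in $I_v$, and write $\E$ for the average over all environments.
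A variation of $\log(1,x_v,y_v)$ is a function $\delta(\tau)$ modulo constants, that is, a vector in a two-dimensional space.
It induces at edge $0$ the variation $(M_v\delta)(\tau)=\lan\delta(\tau_v)|\tau_0=\tau\ran$.
A marginal mode is a positive semidefinite $2\times2$ matrix $W_v=W(\omega_v)$ such that
\begin{equation}
W_0=\sum_{i=1}^kM_iW_iM_i^T .
\label{mode}
\end{equation}
Take three edges at a common site. On each of them draw an independent centered Gaussian vector $\delta_j$,
whose covariance is the matrix $W$ of the half-tree beyond that edge, and regard it as a function of $\tau_j$. We define
\begin{equation}
w_1=\E\,\lan\delta_0\delta_1\ran_c\lan\delta_1\delta_2\ran_c\lan\delta_2\delta_0\ran_c,\qquad
w_2=\tfrac12\,\E\,\lan\delta_0\delta_1\delta_2\ran_c^2,\qquad \lambda=\frac{w_2}{w_1},
\label{lambda}
\end{equation}
where $\lan\cdots\ran_c$ denotes a cumulant, and $\E$ includes the Gaussian averages.

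{\em Theorem.} There is an activity $0<\zeta_d<\infty$ such that $q=0$ for $\zeta<\zeta_d$ and $q>0$ at $\zeta_d$. At $\zeta=\zeta_d$ the following hold.

(1) Eq.\ (\ref{mode}) has a nonzero integrable solution, unique up to a factor, and $0<\lambda\le1$.

(2) For every local $F$ there is $h_F\ge0$ such that $C_F(t)-C_F(\infty)=[h_F+o(1)]\,\psi(t)$ as $t\to\infty$.

(3) The ratio of the two sides of Eq.\ (\ref{mcteq}) tends to one.
Moreover $\psi(ut)/\psi(t)\to u^{-a}$ for all $u>0$, where $a\in[0,1/2)$ solves Eq.\ (\ref{gamma}). In particular $\psi(t)=t^{-a+o(1)}$.

(4) For the grand-canonical algorithm of Ref.\ \cite{dmc}, which also displaces particles,
the plateau is the same, and $\phi(t)-q$ stays between two positive multiples of $\psi(t)$.

Below, $\lesssim$ and $\asymp$ denote inequalities up to constants that depend only on $z$ and $\zeta$.
A subscript indicates a further dependence.

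We begin with some properties of the messages.
Locally in $\zeta$, all messages lie in a compact rectangle $K\subset(0,\infty)^2$, which Eq.\ (\ref{bp}) maps into its interior.
Let $P$ be the law of $\omega_v$ given $\tau_v=0$.
By Bayes' rule, the law given $\up$ or $\dn$ is $P$ reweighted by $x/\bar x$ or $y/\bar y$.
Hence $\eta$ has mean $\bar\eta$ under $P$.
Its law is a fixed point of the map $\mathcal T$ that draws $k$ independent messages, applies Eq.\ (\ref{bp}) and reweights by $R+\zeta S$.
Also, given the environments of any half-trees disjoint from $I_v$, the law of $\omega_v$ lies between two fixed multiples of $P$.
We call this quasi-independence.
Whatever the state of its parent, an edge is in state $0$ with probability bounded below.
Therefore $\|M_v\|\lesssim\theta^n$ for $v\in\partial_n$, with $\theta<1$.

In the coordinates $(\log(1+x),y)$, the message $\eta_0=(x,y)$ depends only on the sum of the $k$ incoming ones.
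All the $M_i$ are then represented by the same matrix,
\begin{equation}
D=\begin{pmatrix}-xy/(1+x)&-x^2/(1+x)\\ y(1-y)&-xy\end{pmatrix},\qquad \det D=\frac{x^2y}{1+x}>0 .
\label{D}
\end{equation}
Its eigenvalues are real only if $y\ge4(1+x)/(2+x)^2$, which implies $y\ge1/(1+x)$.
The latter region is convex and does not contain the mean $\bar\eta$.
Hence $D$ has nonreal eigenvalues with positive probability.

For a fixed point $P$ of $\mathcal T$, let $r$ be the spectral radius of the operator
\[
(\mathcal LY)(\eta_1)=k\int\frac{R+\zeta S}{\bar R+\zeta\bar S}\,M_1^TY(\eta_0)M_1\,dP(\eta_2)\cdots dP(\eta_k),
\]
acting on continuous fields of quadratic forms on $K$. Let $\kappa_n=\E\sum_{v\in\partial_n}\|M_v\|^2$.
The norm $\|M_v\|$ is comparable to the largest $2\times2$ minor of the transition matrix from $\tau_0$ to $\tau_v$.
Moving $\eta_v$ within $K$ multiplies the rows and columns of that matrix by factors $\asymp1$, so it changes $\|M_v\|$ by a factor $\asymp1$.
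It follows that $\kappa_n\asymp\|\mathcal L^n\|$, so that $\kappa_n^{1/n}\to r$ and $\kappa_n\gtrsim r^n$.
For $F\ge0$ put $\Sigma_n[F]=\sum_{v\in\partial_n}\|M_v\|^2F(\omega_v)$. By quasi-independence,
\begin{equation}
\E\,\Sigma_n[F]\asymp\kappa_n\|F\|_1,\qquad
\|\Sigma_n[F]\|_2\lesssim\theta^n\kappa_n^{1/2}\|F\|_2+\|F\|_1\sum_{j<n}\theta^j\kappa_j^{1/2}\kappa_{n-j-1},
\label{cascade}
\end{equation}
where the norms refer to $\E$.
For the second bound, as for random cascades \cite{kp}, group the pairs of edges by their last common ancestor $w\in\partial_j$,
and use $\|M_w\|^4\lesssim\theta^{2j}\|M_w\|^2$.

We now locate the transition. Reconstruction is impossible for small $\zeta$, by Dobrushin's condition \cite{books}.
As $\zeta\to\infty$ we have $\bar x\to\infty$ and $\bar y\to0$.
Then, with probability $1-o(1)$, an empty site has no empty grandchild, while an occupied site has at least $k-1\ge3$ of them.
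Starting from the frozen edges, declare a site empty if at most one of its grandchildren was declared empty.
The worst conditional error probability obeys $\epsilon_{n+1}\le o(1)+k^4\epsilon_n^2$ with $\epsilon_0=0$, so it stays small.
Reconstruction is thus possible for large $\zeta$. We define $\zeta_d$ as the infimum of the activities at which it is possible.

A fixed point $P$ with $r<1$, at some activity $\zeta_0$, is stable in the following sense.
For $\zeta$ near $\zeta_0$ there is a fixed point near $P$, which attracts all laws of mean $\bar\eta(\zeta)$ in a fixed weak neighborhood of $P$.
To see this, take $r<r'<1$ and $Y=\sum_nr'^{-n}\mathcal L^n\mathrm{Id}$, so that $\mathcal LY\le r'Y$.
In the spirit of the contraction method \cite{rr}, define
\[
d(P',P'')=\sup\Big\{\int F\,d(P'-P''):\ -Y\le\mathrm{Hess}\,F\le Y\Big\},
\]
in the coordinates $(x,y)$. On laws with a given mean, $d$ metrizes weak convergence.
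Both $R+\zeta S$ and $(R+\zeta S)\eta_0$ are affine in $\eta_1$.
So the Hessian in $\eta_1$ of $(R+\zeta S)F(\eta_0)$ is $(R+\zeta S)M_1^T(\mathrm{Hess}\,F)M_1$.
Changing the $k$ arguments of $\mathcal T$ one at a time, we find that $\mathcal T$ contracts $d$ by a fixed factor,
for laws weakly close to $P$ and $\zeta$ close to $\zeta_0$.
If $P$ is translated to have mean $\bar\eta(\zeta)$, then $\mathcal T$ moves it by $o(1)$ as $\zeta\to\zeta_0$.
A small ball around it is therefore invariant, and Banach's theorem gives the claim.

The trivial fixed point has $r=k\det D=k\bar x^2/[(1+\bar x)(1+k\bar x)]<1$ at every $\zeta$.
Since the law of the messages at finite depth is continuous in $\zeta$, the set where reconstruction is impossible is open.
So reconstruction is possible at $\zeta_d$.
A function with $|\nabla g|=0$ is tail measurable, so the dynamics is ergodic in each state, and $C_F(\infty)$ is the variance of $\lan F\ran$.
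This proves the statement on $q$.

Furthermore $r\ge1$ at $\zeta_d$. Otherwise there would be a nontrivial fixed point at some $\zeta<\zeta_d$.
Such a fixed point describes noisy observations of $\partial_n$ whose information about $\tau_0$ does not depend on $n$, so it implies reconstruction \cite{mezmon}.
From now on $\zeta=\zeta_d$.

We next construct the mode. For $\beta<1/r$, normalize $\sum_n\beta^n\sum_{v\in\partial_n}M_vM_v^T$ to have mean trace one.
The normalization diverges as $\beta\to1/r$, and the result is bounded in $L^2$ by Eq.\ (\ref{cascade}) and $r\ge1$.
A weak limit $W\ne0$ solves $rW_0=\sum_iM_iW_iM_i^T$.
The rank of $W_0$ is at least that of $W_i$ and has the same law, so the ranks are equal almost surely.
In the coordinates of Eq.\ (\ref{D}), $W_1$ and $W_2$ then have the same range.
By quasi-independence this range is deterministic, and it is invariant under $D$.
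It cannot be a line, so $W$ is positive definite.

Let $f$ be a centered Gaussian vector whose covariance is the matrix $W$ of the half-tree above edge $0$, and include it in $\E$.
Let $m=(f-\lan f\ran)\pi_0$, a signed measure of zero mass on the three states, and let $m_v=M_v^Tm$.
Quasi-independence gives $\E[mm^T|\omega_0]\asymp\mathrm{Id}$.
If $F_v=F(\omega_v,\pi_v;m_v)$ is quadratic in $m_v$, then
\begin{equation}
\sum_{v\in\partial_n}\E F_v=r^n\,\E F_0 .
\label{stat}
\end{equation}
Indeed, the equation for the matrix $W$ of the half-tree above a child $i$ has $k$ terms.
They contribute equally by symmetry, and one of them comes from edge $0$.
This gives $k\,\E F_i=r\,\E F_0$, and we iterate.
We write $W(m)=m^TWm$, and fix the scale of $W$ by $\E W_0(m)=1$.

The mode is unique in a strong sense: any integrable $\tilde W\ge0$ with $r\tilde W_0\ge\sum_iM_i\tilde W_iM_i^T$ is a multiple of $W$.
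By Eq.\ (\ref{stat}) the inequality must be an equality. Put $V=W+\tilde W$ and
\[
Z(m)=\max_{m'}\,[2m^TWm'-V(m')],
\]
where the maximum is attained at $m'=Jm$, with $J=V^{-1}W$.
Then $rZ_0(m)\le\sum_iZ_i(m_i)$, and Eq.\ (\ref{stat}) again forces equality.
The maximizers must therefore match, $M_i^TJ_0=J_iM_i^T$.
In the coordinates of Eq.\ (\ref{D}) this gives $J_1=J_2$, so $J$ is deterministic and commutes with $D^T$.
Since $J$ is diagonalizable with real eigenvalues, it is a scalar.

We now turn to the dynamics. For $s>0$ define the quadratic form
\[
Q(g)=\lan g^2+|\nabla g|^2/s\ran .
\]
Let $\nu_v^\tau$ be the law of $I_v$ given $\tau_v=\tau$, and let $Q_v^\tau$ be the same form built on $\nu_v^\tau$.
On functions of $I_v$ we have $Q=\sum_\tau\pi_v(\tau)Q_v^\tau\asymp Q_v^0$.
The norm of a linear functional $A$ is defined by $\|A\|^2=\sup_gA(g)^2/Q(g)$, with the form appropriate to its domain.
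If $A$ has a density, $\|A\|^2$ is $s$ times the Laplace transform of the autocorrelation of that density.

Erasing a finite set $B$ of edges is always allowed, and changes the weight of a configuration by a bounded factor. Hence, for $s\le1$,
\begin{equation}
Q(g\circ r_B)\lesssim_BQ(g),\qquad \lan(g-g\circ r_B)^2\ran\lesssim_Bs\,Q(g),
\label{erase}
\end{equation}
and likewise for $Q_v^\tau$. For a function $g$ of $I_v$, let $\hat g$ be $g$ with the children of $v$ erased.
If $g$ is defined on the support of one $\nu_v^\tau$, then $\hat g$ is defined on all three, with comparable norms.

A measure $m$ of zero mass on the states of $v$ gives the functionals $m(g)=\sum_\tau m(\tau)\nu_v^\tau(g)$ and $\hat m(g)=m(\hat g)$.
Let $X_v(m)=\|m\|^2$ for the form $Q$ on functions of $I_v$, and let $X_v^\tau(m)=\|\hat m\|^2$ for the form $Q_v^\tau$.
Let $c_v^\tau(t;m)$ be the autocorrelation that corresponds to $X_v^\tau$.
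The objects with a superscript $\tau$ depend only on $\omega_v$.
The quadratic forms $X_v,X_v^\tau$ are all $\gtrsim s|m|^2$, as one sees by testing on a function of one grandchild, since $D$ is invertible.
By Eq.\ (\ref{erase}) they are comparable to each other, and norms of tensor products of the $\hat m$ are likewise comparable for different $\tau$.
We put
\[
\xi_v=\tr X_v^0,\qquad c(t)=\E\,c_0^0(t;m),\qquad G_j(s)=s\int_0^\infty e^{-st}c(t)^j\,dt,\qquad G=G_1 .
\]
Then $G\asymp\E\,\xi_0$, and $G\to0$ as $s\to0$ by ergodicity.

Define the functions $u_v$ and $u_v^\tau$ of $I_v$ by $Q(u_v,g)=m_v(g)$ and $Q_v^\tau(u_v^\tau,g)=\hat m_v(g)$ for all functions $g$ of $I_v$.
The conditional means $\bar u_v(\tau)=\nu_v^\tau(u_v)$ form the vector $X_vm_v$, so $\lan\bar u_v\ran=0$ and $|\bar u_v|\lesssim\xi_v|m_v|$.
Let $U_L=\sum_{v\in\partial_L}u_v$ and $\Delta_L=u_0-U_L$.
Different $u_v$ depend on disjoint sets of edges, which are independent given $\partial_L$. Expanding the square gives the exact identity
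\begin{equation}
Q(\Delta_L)=X_0(m)-\sum_{v\in\partial_L}X_v(m_v)+\sum_{v\ne v'}\lan\bar u_v\bar u_{v'}\ran .
\label{identity}
\end{equation}
Its mean is $(1-r^L)\E X_0(m)+O_L(G^2)$, and it cannot be negative. Since $G\to0$ and $r\ge1$, we conclude that $r=1$.
Eq.\ (\ref{stat}) now gives $\kappa_n\lesssim1$, and the first two terms of Eq.\ (\ref{identity}) cancel on average.

Let $e_v=s^{-1}\sum_i\lan(u_v-u_v\circ r_i)^2\ran$, where $i$ runs over the children of $v$. We have
\begin{equation}
\E Q(\Delta_L)\lesssim_LG^2,\qquad \E e_0\lesssim G^2,\qquad s\lesssim G^2,\qquad \E\,\xi_0^2\lesssim G^2 .
\label{first}
\end{equation}
The first bound was just shown. The second follows from $e_0\le Q(\Delta_1)$, since $U_1$ does not depend on $\partial_1$.
For the third, take $g=\delta(\tau_1)$ with a unit vector $\delta$ such that $m_1(\delta)\gtrsim|m|$.
Then $Q(g)\lesssim1/s$ and $Q(\Delta_1,g)=m_1(\delta)-\sum_i\lan\bar u_ig\ran$, where the sum vanishes in mean square as $s\to0$.
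So $\E Q(\Delta_1)\gtrsim s$.
For the fourth, average Eq.\ (\ref{identity}) given $\omega_0$.
This bounds $\xi_0$ by a constant times $\Sigma_L[\xi]$, plus a positive remainder of mean $O_L(G^2)$.
As $\xi_0\lesssim1$, Eq.\ (\ref{cascade}) gives $\E\xi_0^2\lesssim\theta^{2L}\E\xi_0^2+O_L(G^2)$, and we take $L$ large.

We must then show that the slow response of a subtree hardly depends on the state of the edge above it. Define
\[
\Xi_v^\tau(g)=Q_v^\tau(u_v,g)-\hat m_v(g),\qquad
N_v(m_v)=s|m_v|^2+\sum_\tau Q_v^\tau(u_v^\tau-u_v^0),\qquad N=\E\,\tr N_0 .
\]
The quadratic form $N_v$ depends only on $\omega_v$.
We have $\|\Xi_v^\tau\|^2=Q_v^\tau(u_v-u_v^\tau)$, and $u_v^0$ solves the equation for $u_v$ up to a functional of squared norm $\lesssim N_v(m_v)$. Therefore
\begin{equation}
s|m_v|^2+\sum_\tau\|\Xi_v^\tau\|^2\asymp N_v(m_v),\qquad
\|X_v-X_v^0\|+\|X_v^\tau-X_v^0\|\lesssim(\xi_v\,\tr N_v)^{1/2}.
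\label{Nv}
\end{equation}
The mass $\Xi_v^\tau(1)$ is $\bar u_v(\tau)$. We also need
\begin{equation}
\Xi_v^\tau(g)^2\lesssim(|m_v|^2+e_v/s)\,\nu_v^\tau(g^2).
\label{L2}
\end{equation}
To obtain it, multiply $g$ by the density of $\nu_v^\tau$ with respect to the law of $I_v$, and use the product $g'$ in $Q(u_v,g')=m_v(g')$.
This density is bounded and depends only on the children of $v$.
So $Q(u_v,g')$ and $Q_v^\tau(u_v,g)$ differ only in the gradient terms at the children, which are controlled by $e_v$.

Let $b$ be the configuration of the edges of depth at most $L$.
Given $b$, the sets $I_v$ with $v\in\partial_L$ are independent. Let $Q^b$ be the form of this product system.
Then $\lan Q^b(g)\ran\le Q(g)$, and $\lan Q^b(U,g)\ran=Q(U,g)$ if $U$ does not depend on $b$.
Given functionals $A_v$ on some of the $I_v$, write $[\otimes A_v]$ for the functional that applies them and averages over the remaining $I_v$, given $b$.
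When the $A_v$ have zero mass, such functionals are orthogonal for different sets of edges $v$.
The squared norm of $[\otimes\hat m_v]$ is $s\int e^{-st}\prod c_v^{b_v}dt$. By definition,
\begin{equation}
Q^b(U_L,\cdot\,)=\sum_v[\hat m_v]+\sum_v[\Xi_v^{b_v}].
\label{block}
\end{equation}
Let $g^\circ$ be $g$ with all edges of depth at most $L+1$ erased.
We use two rules, valid for the norm of $Q$ and for that of $Q_0^\tau$.

{\em Rule 1.} Call local any combination of $m$, $\hat m$ and averages over $b$ of terms $[\otimes\hat m_v]$.
By Eq.\ (\ref{erase}), up to an error of norm $O_L(\sqrt s)$ times its coefficients, a local functional equals
$\sum_\sigma p(\sigma)(\otimes_v\nu_v^{\sigma_v})(g^\circ)$, where $p$ is a signed measure on the states of $\partial_L$.
Expand each $\nu_v^{\sigma_v}$ as $\nu_v^0$ plus a term of zero mass.
If all marginals of $p$ on $j-1$ edges vanish, every surviving term has at least $j$ factors of zero mass.
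With coefficients $\lesssim_L|m|$, the mean squared norm is then $\lesssim_Ls+G_j$.
If the marginal on one edge $v$ vanishes, every surviving term has a factor of zero mass at some $v'\ne v$.

{\em Rule 2.} Let $A$ be $\Xi_v^{b_v}$, or $g\mapsto\Xi_v^\tau(\hat g)$ for any $\tau$.
Then $[A](g)$ can be replaced by $(A\otimes\bigotimes_{v'\ne v}\nu_{v'}^0)(g^\circ)$, which does not otherwise involve $b$.
For any $s_0\in(0,1]$ the error has mean squared norm
\begin{equation}
\lesssim_LG(s_0)N+G^2/s_0 .
\label{rule2}
\end{equation}
Indeed, by Eqs.\ (\ref{erase}) and (\ref{L2}), passing to $g^\circ$ costs $s|m_v|^2+e_v$ in squared norm.
Replacing the $\nu_{v'}^{b_{v'}}$ by $\nu_{v'}^0$ produces terms that contain $A$ and a factor of zero mass at some $v'$.
In the spectral representation of the product system use
\[
\frac{s}{s+E+E'}\le2\,\frac{s}{s+E}\,\frac{s_0}{s_0+E'}+\frac{s}{s_0}.
\]
Such a term has squared norm $\lesssim_LN_v(m_v)\,\xi_{v'}(s_0)+(s|m_v|^2+e_v)/s_0$.
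Quasi-independence and Eqs.\ (\ref{stat}) and (\ref{first}) give Eq.\ (\ref{rule2}).

Average Eq.\ (\ref{block}) given $\tau_0=\tau$. This yields
\[
\Xi_0^\tau=Q_0^\tau(\Delta_L,\cdot\,)+\Big(\sum_v\lan[\hat m_v]\,|\,\tau\ran-\hat m\Big)+\sum_v\lan[\Xi_v^{b_v}]\,|\,\tau\ran .
\]
The first term is controlled by Eq.\ (\ref{first}). The second is local with vanishing one-edge marginals, so it contributes $O_L(s+G_2)$.
In the third, two applications of Rule 2 replace $\Xi_v^{b_v}$ by
\[
\bar\Xi_v(g)=\sum_{\tau'}\lan 1_{\tau_v=\tau'}|\tau_0=\tau\ran\,\Xi_v^{\tau'}(\hat g).
\]
With the weights $\pi_v(\tau')$ this sum would vanish identically, by the equation for $u_v$.
The actual weights differ from these by $O(\theta^L)$, so $\|\bar\Xi_v\|^2\lesssim\theta^{2L}N_v(m_v)$.
The parts of zero mass of the $[\bar\Xi_v]$ are orthogonal, and the masses contribute $O_L(\E\xi_0^2)$.
With Eq.\ (\ref{stat}) we get
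\[
N\lesssim\theta^{2L}N+O_L\big(G(s_0)N+G^2/s_0+G_2\big).
\]
Taking first $L$ large and then $s_0$ small, we obtain
\begin{equation}
N\lesssim G^2+G_2 .
\label{N1}
\end{equation}

To bound $G_2$, we average Eq.\ (\ref{block}) without conditioning:
\begin{equation}
Q(\Delta_L,\cdot\,)=\Big(m-\sum_v\lan[\hat m_v]\ran\Big)-\sum_v\lan[\Xi_v^{b_v}]\ran .
\label{residual}
\end{equation}
The squared norm of this functional is $Q(\Delta_L)$.
The first term is local. Its marginal on two edges is the third cumulant
$T_{vv'}(\delta,\delta')=\lan f(\tau_0)\,\delta(\tau_v)\,\delta'(\tau_{v'})\ran_c$, which has zero mass in each argument.
Take $L=1$. Now $\bar\Xi_v=0$, so the last term obeys Eq.\ (\ref{rule2}).
Testing the local term on functions of $I_1\cup I_2$, with the children of $1$ and $2$ erased, gives
\begin{equation}
s\int_0^\infty dt\,e^{-st}\iint\mathcal K\,d\varrho_t\,d\varrho_t\lesssim G(s_0)N+G^2/s_0 .
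\label{lower}
\end{equation}
Here $\varrho_t$ is the measure on pairs $(\eta,\delta)$, $|\delta|=1$, obtained by diagonalizing $c^0_1(t)$ and averaging over $\omega_1$. Its mass is $\asymp c(t)$.
The kernel $\mathcal K\ge0$ is the mean of $T_{12}(\delta_1,\delta_2)^2$ given $\eta_1,\eta_2$, and is continuous.

We claim that $\mathcal K>0$ on the diagonal. Let $\eta_1=\eta_2$ and $\delta_1=\delta_2=\delta\neq0$, with $\delta(0)=0$.
Put $\gamma=\delta(\up)x_1/(1+x_1)$ and $\bar\delta=\lan\delta(\tau_1)\ran$, and let $p_0$ be the probability that the common site is empty.
The average of $(\delta(\tau_1)-\bar\delta)(\delta(\tau_2)-\bar\delta)$ is $\bar\delta^2$ given $\tau_0=\up$.
It is $(\gamma-\bar\delta)^2$ given $\tau_0=\dn$, and $p_0\gamma^2-\bar\delta^2$ without conditioning.
Since $f$ has a nondegenerate covariance, $\mathcal K=0$ requires these three numbers to agree almost surely.
This forces $p_0=1/2$, that is, $\prod_j(1+x_j)=\zeta\sum_jy_j$ over the $z$ branches of the site.
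Choose two distinct messages in the support of $P$.
Give the first to zero, one or two of the other $z-2$ branches, and the second to the rest.
The left side then forms a geometric progression and the right side an arithmetic one.
They agree only if both are constant, so the two messages would coincide. This proves the claim.

Cover the compact set of pairs $(\eta,\delta)$ by finitely many cells on which $\mathcal K$ is bounded below.
We get $\iint\mathcal K\,d\varrho_t\,d\varrho_t\gtrsim c(t)^2$. The same argument with $W$ in place of $c^0(t)$ gives $w_2>0$.
Eqs.\ (\ref{N1}) and (\ref{lower}), with $s_0$ small, now yield
\begin{equation}
G_2\lesssim G^2,\qquad N\lesssim G^2 .
\label{apriori}
\end{equation}

The first of these is a reverse H\"older inequality, which improves itself as in Gehring's lemma \cite{gehring}.
Let $H_j(t)=\int_0^tc^j$. As $c$ decreases, $G_j(1/t)\asymp H_j(t)/t$, so $H_2\le AH_1^2/t$ for some constant $A\ge1$.
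The Cauchy--Schwarz inequality gives $H_1(t/4A)\le H_1(t)/2$, hence $H_1(t)\le2t\,c(t/4A)$.
Replacing $t$ by $4At$, we get $H_1(t)\lesssim tc(t)$, and so $H_2\lesssim tH_2'$.
Thus $H_2(t)/t^\alpha$ increases for some $\alpha\in(0,1)$. For $\ell\ge1$ it follows that
\begin{equation}
c(t)\asymp G(1/t),\qquad c(t/\ell)\lesssim\ell^{(1-\alpha)/2}c(t),\qquad G_2(\ell s)\lesssim\ell^{1-\alpha}G_2(s),\qquad s+G_3=o(G^2).
\label{regular}
\end{equation}

We can now identify the slow mode.
By Eq.\ (\ref{first}), $X^0_0/G$ is bounded in $L^2$.
By Eqs.\ (\ref{identity}), (\ref{Nv}) and (\ref{apriori}), every weak limit as $s\to0$ satisfies $\tilde W_0\ge\sum_iM_i\tilde W_iM_i^T$.
It is therefore a multiple of $W$, and equals $W$ by our normalization. We obtain, weakly in $L^2$,
\begin{equation}
X_v^\tau(s)/G(s)\to W_v\quad(s\to0),\qquad c_v^\tau(t)/c(t)\to W_v\quad(t\to\infty).
\label{limit}
\end{equation}
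To deduce the second limit from the first, pair $c_v^\tau$ with a bounded positive test field, and rescale time by a sequence $t_n\to\infty$.
After division by $c(t_n)$, this function and $c$ are completely monotone, and dominated according to Eq.\ (\ref{regular}).
Along subsequences they converge together with their Laplace transforms, and the first limit makes the limiting transforms proportional.

We then compute $\E Q(\Delta_L)$ in two ways, at fixed $L$ and for $s\to0$. The first uses Eq.\ (\ref{identity}).
In $\lan\bar u_v\bar u_{v'}\ran$ we may replace $X_v,X_{v'}$ by $X^0_v,X^0_{v'}$, by Eq.\ (\ref{Nv}).
We may then replace these by $GW_v,GW_{v'}$, by Eq.\ (\ref{limit}) and quasi-independence.
Group the pairs $v,v'$ by the site where their paths branch.
Eq.\ (\ref{mode}) sums over the descendants of the two branches, and Eq.\ (\ref{stat}) shows that each of the $L$ levels contributes equally. Hence
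\begin{equation}
\E Q(\Delta_L)=[Lk(k-1)w_1+o(1)]\,G^2 .
\label{left}
\end{equation}

The second way uses Eq.\ (\ref{residual}). We first bound its last term, uniformly in $L$.
Write $\Xi_v^\tau=\Xi_v'^{\,\tau}+\bar u_v(\tau)\nu_v^\tau$, and let $m_v'=\bar u_v\pi_v$.
The functionals $[\Xi_v'^{\,b_v}+\hat m_v']$ have zero mass, so they are orthogonal.
By Eqs.\ (\ref{stat}) and (\ref{Nv}) their sum has mean squared norm $\lesssim N\lesssim G^2$, with a constant independent of $L$.
What remains for each $v$ is the local functional $\lan\bar u_vg\ran-\lan[\hat m'_v](g)\ran$, whose marginal on $v$ vanishes.
By Rule 1 its mean squared norm is $\lesssim_L\sum_{v'\neq v}\E\,\xi_v^2(s+\xi_{v'})=o(G^2)$.

The local term of Eq.\ (\ref{residual}) equals $\lan A^b\ran$, where $A^b=\sum_{v<v'}[\hat T_{vv'}]$,
up to a local functional whose two-edge marginals vanish.
By Rule 1 and Eq.\ (\ref{regular}), the latter has mean squared norm $o(G^2)$. We claim that
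\begin{equation}
\E\,\|\lan A^b\ran\|^2=\E\,\lan\|A^b\|^2\ran+o(G^2).
\label{swap}
\end{equation}
Let $U^b$ be defined by $Q^b(U^b,\cdot\,)=A^b$.
It suffices to find functions $\tilde U$, independent of $b$, for which $\E\lan Q^b(U^b-\tilde U)\ran$ is an arbitrarily small fraction of $G^2$.
Then $Q(\tilde U,\cdot\,)$ approximates $\lan A^b\ran$, and its squared norm is $\lan Q^b(\tilde U)\ran$.

Each term of $U^b$ is the function $1/(1+E+E')$ of the relaxation rates in $I_v$ and $I_{v'}$, in units of $s$, applied to the density of $\hat T_{vv'}$.
Approximate this function by a finite combination of products $1/[(\ell+E)(\ell'+E')]$ with $\ell,\ell'>0$,
with an error at most $\epsilon(1+E+E')^{-1+\alpha/4}$.
This is possible by the Hahn--Banach theorem, because a measure that annihilates all such products has zero Stieltjes transform.
By Eq.\ (\ref{regular}), the mean squared error is
\[
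\lesssim_L\epsilon^2\sum_{j\ge0}2^{-j(1-\alpha/2)}G_2(2^js)\lesssim\epsilon^2G^2 .
\]
The approximant is a finite combination of products of solutions $u_v^{b_v}$ and $u_{v'}^{b_{v'}}$, for suitable sources, at frequencies $\ell s$ and $\ell's$.
Replace them by $u_v^0$ and $u_{v'}^0$.
Since $Q^b(g\otimes g')\le Q^b(g)Q^b(g')$, the mean squared error is $O_{L,\epsilon}(G^3)$, by Eq.\ (\ref{apriori}).
The result does not depend on $b$, which proves Eq.\ (\ref{swap}).

By orthogonality, $\|A^b\|^2$ is the sum over pairs of $s\int e^{-st}$ times the contraction of $T_{vv'}\otimes T_{vv'}$ with $c_v^{b_v}(t)\otimes c_{v'}^{b_{v'}}(t)$.
Bounded times contribute only $O_L(s)$. At large times we use Eq.\ (\ref{limit}), and group the pairs as before.
The right side of Eq.\ (\ref{swap}) is then $Lk(k-1)w_2G_2+o(G^2)$.
Comparing with Eq.\ (\ref{left}) through the triangle inequality, we find
\[
\limsup_{s\to0}\Big|\sqrt{w_1}-\sqrt{w_2G_2/G^2}\Big|\lesssim L^{-1/2}.
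\]
Letting $L\to\infty$ gives $G_2/G^2\to w_1/w_2$, which is Eq.\ (\ref{mcteq}) for $c(t)$.
Since $G^2\le G_2$ and $w_2>0$, we have $0<\lambda\le1$. This completes the proof of (1).

To obtain the exponent, consider the set $\mathcal S$ of limits of $c(t_n\,\cdot)/c(t_n)$ with $t_n\to\infty$.
By Eq.\ (\ref{regular}) it is a compact set of completely monotone functions $\chi$, invariant under $\chi\mapsto\chi(t\,\cdot)/\chi(t)$.
The local exponent $p(t)=-t\chi'(t)/\chi(t)$ is bounded.
By dominated convergence each $\chi$ solves Eq.\ (\ref{mcteq}) exactly, that is, $\lambda\chi^2=(\chi*\chi)'$.
Write this equation at time one for the function $\chi(t\,\cdot)/\chi(t)$, and differentiate at $t=1$. An integration by parts gives
\[
\int_0^1[p(1)-p(u)]\,\chi(u)\,\chi'(1-u)\,du=0 .
\]
Choose $\chi$ that maximizes or minimizes $p(1)$ on $\mathcal S$. By invariance, $p(1)-p(u)$ has a fixed sign.
Either $\chi$ is constant or $\chi'<0$ everywhere, and in both cases $p$ is constant on $(0,1]$.
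So $\chi$ is a power there, and the equation fixes its exponent through Eq.\ (\ref{gamma}), whose left side is strictly decreasing on $[0,1/2)$.
The maximum and the minimum thus both equal $a$, and $\mathcal S$ contains only $t^{-a}$.

Finally we return to the physical observables.
Given $F$, let $b$ be the configuration in a ball around a site that contains the support of $F$.
For each outermost edge $v$ of the ball, let $m_v$ be the marginal on $\tau_v$ of the state weighted by $F-\lan F\ran$.
Eq.\ (\ref{block}) and Rule 1 apply unchanged on the whole tree.
They show that $Q(\sum_vu_v,\cdot\,)$ differs from the functional with density $F-\lan F\ran$ by a mean squared norm $\lesssim_Fs+G_2+N\lesssim G^2$. Hence
\[
s\int_0^\infty e^{-st}[C_F(t)-C_F(\infty)]\,dt=\Big[\E\sum_vW_v(m_v)+o(1)\Big]G(s).
\]
As for Eq.\ (\ref{limit}), it follows that $[C_F(t)-C_F(\infty)]/c(t)$ tends to the same constant.
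This constant is positive for the indicator of an arrow, because $W$ is positive definite. This proves (2) and (3).

In the algorithm of Ref.\ \cite{dmc}, each displacement is an erasure followed by a creation.
Its Dirichlet form therefore lies between two multiples of ours, in every state.
So the plateau is the same, and the excess $\tilde\psi$ over it satisfies $s\int e^{-st}\tilde\psi\,dt\asymp G(s)$.
Monotonicity gives $\tilde\psi(t)\lesssim c(t)$.
Splitting the integral at $t$, with $s=1/\ell t$, and using Eq.\ (\ref{regular}), we get
$\ell^{-1/2}c(t)\lesssim\tilde\psi(t)+c(t)/\ell$. A large $\ell$ gives $\tilde\psi\gtrsim c$, and proves (4).

In conclusion, the discontinuous plateau, the factorization property, the critical equation and the exponent relation of MCT
are exact for this lattice glass at finite connectivity.
The exponent parameter is the static ratio (\ref{lambda}), in agreement with the replica prediction \cite{calta}.
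We have not evaluated it numerically. Doing so would give a test of the fitted value $0.785$ with no free parameter.
The proof does not exclude the degenerate value $\lambda=1$, for which the theorem gives a decay slower than any power.
It concerns the critical point, and does not reach the exponents $b$ and $\gamma$ of MCT or the dynamical susceptibility.
For the canonical dynamics used in the measurements of Ref.\ \cite{dmc}, the Dirichlet form is at most a multiple of ours.
The Laplace transform of $\phi-q$ is then at least a multiple of the one found here, and the matching upper bound remains open.

\begin{thebibliography}{99}
\bibitem{notagraph} The tree is the local limit of a random regular graph.
Our results describe the graph, with the limit of infinite size taken before that of long times, whenever its Gibbs measure converges locally to $\mu$.
The simulations of Ref.\ \cite{dmc} support this up to the transition, but we do not prove it.
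\end{thebibliography}

\end{document}
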